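\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\spn}[1]{\langle #1\rangle}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{THM}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}
\title[Reconstruction of generic circuits]{Reconstruction of generic arithmetic circuits of arbitrary depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a randomized polynomial time algorithm which recovers a generic fully
connected arithmetic circuit of any depth from the values of its single output,
when the widths of its layers decrease geometrically. Circuits of this shape
simulate all circuits of polynomial size and degree. We also solve, in
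characteristic zero, the functional decomposition problem for generic
compositions of polynomial self-maps in $n\ge3$ variables, in all degrees and
for any number of factors. In both cases the decomposition is unique.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The space of layered circuits}

Fix widths $n=n_0,n_1,\dots,n_L$ and degrees $m_1,\dots,m_L\ge2$. A
\emph{circuit} of this shape is a sequence of polynomial maps
$$
\C^{n_0}\xrightarrow{\ h_1\ }\C^{n_1}\xrightarrow{\ h_2\ }\cdots
\xrightarrow{\ h_L\ }\C^{n_L},\qquad \deg h_i\le m_i,\quad h_i(0)=0 .
$$
It has \emph{depth} $L$ and computes $f=h_L\circ\dots\circ h_1$, a map of degree
at most $D=m_1\cdots m_L$. The circuit is \emph{quadratic} if all components of
all layers $h_i$ are quadratic forms. The circuits of a given shape form a
vector space, and so do the quadratic ones.

The map $f$ does not change when each $h_i$ is replaced by
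$A_i^{-1}\circ h_i\circ A_{i-1}$, where the $A_i$ are invertible linear maps and
$A_0$, $A_L$ are identities. Circuits related in this way are \emph{equivalent}.
Suppose that the shape is known, that the coefficients are unknown integers, and
that we may ask for the value of $f$ at any rational point. A randomized
algorithm \emph{reconstructs} the circuit if it outputs an equivalent one with
probability at least $3/4$. For background on reconstruction see
\cite[Chapter 5]{SY}.

\subsection{Decomposition of square maps}

Call a circuit \emph{square} if all its widths equal $n$. For $L=2$ the recovery
of the layers is the functional decomposition problem, on whose presumed
difficulty Patarin and Goubin \cite{PG} based their two-round cryptosystems.
Algorithms were proposed by Ye, Dai and Lam \cite{YDL} for quadratic layers and
by Faug\`ere and Perret \cite{FP1,FP2} for arbitrary degrees. Their success
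depends on rank conditions. Generic correctness was proved by Faug\`ere, von zur
Gathen and Perret \cite{FGP} for $m_1=2$, $m_2\in\{2,3\}$, and by Zhao, Feng and
Gao \cite{ZFG} for $m_1=m_2=2$. We know of no proof in other degrees. In
characteristic zero a different algorithm covers all degrees and all depths.

\begin{THM}\label{T:square}
Let $n\ge3$ and $N=\max_i\binom{n+m_i}{n}$. Every square circuit outside a
hypersurface of degree $(nD)^{O(1)}$ can be reconstructed in time polynomial in
$N$, $D$ and the bit length of the coefficients.
\end{THM}

The equation of the hypersurface involves only the terms of highest degree, so
the theorem also applies to homogeneous maps. The algorithm never expands $f$,
which can have exponentially many monomials.

\subsection{Reconstruction on average}

In complexity theory a circuit has a single output, and no efficient
reconstruction algorithm is known for general circuits. This has led to the
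study of random instances. Gupta, Kayal and Lokam \cite{GKL} reconstructed random
multilinear formulas. Gupta, Kayal and Qiao \cite{GKQ} did so for random formulas
in a normal form which simulates all formulas. Later work treats branching
programs whose width is small compared with the number of variables \cite{KNS},
homogeneous circuits of depth three \cite{KS}, and sums of powers of polynomials
of low degree \cite{GKS}.

There are related results in learning theory. Fu, Wang, Nichani and Lee
\cite{FWNL} approximately learn a polynomial of bounded degree in a few quadratic
forms. Tang, Chen, Ding and Fang \cite{TCDF} recover the weight matrices of
input-convex polynomial networks from queries, layer by layer.

These results leave open whether some class which simulates all \emph{circuits},
where intermediate values are reused freely, can be reconstructed on average.

\subsection{Reconstruction of pyramids}

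Fix real numbers $1<\rho\le\sigma<2\rho-1$. A \emph{pyramid} is a quadratic
circuit whose widths satisfy
\begin{equation}\label{E:pyr}
n_L=1,\qquad \rho\, n_i\le n_{i-1}\le\sigma\, n_i+1\quad(1\le i\le L).
\end{equation}
Examples are the widths $2^L,\dots,4,2,1$, or $n_{i-1}=\lceil\rho n_i\rceil$ for
any $\rho>1$. Each gate is an arbitrary quadratic form in all the gates of the
preceding layer. The degree $D=2^L$ is polynomial in $n$, because $n\ge\rho^L$.

Pyramids simulate all circuits of polynomial size and degree
(Proposition \ref{P:universal}). Our main result therefore answers the question
above.

\begin{THM}\label{T:pyramid}
Every pyramid outside a hypersurface of degree $n^{O(1)}$ can be reconstructed in
time polynomial in $n$ and the bit length of the coefficients.
\end{THM}

The exponents depend only on $\rho$ and $\sigma$. In particular there is a
constant $C$ with the following property. If the coefficients are drawn
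independently and uniformly from a set of at least $n^C/\varepsilon$ integers,
the algorithm works for all but a fraction $\varepsilon$ of the pyramids.

A pyramid has more inputs than gates in any one layer, and we prove nothing about
random circuits much wider than their number of inputs. The formulas of
\cite{GKQ} are not restricted in this way, so neither result contains the other.

\subsection{Geometry of the composition map}

Uniqueness holds without the bounds \eqref{E:pyr}.

\begin{THM}\label{T:unique}
Consider square circuits with $n\ge3$, or quadratic circuits with
$n_0>n_1>\dots>n_L=1$. A general circuit is, up to equivalence, the only one of its
kind and shape which computes its map $f$. In the quadratic case, the closure of
the set of forms $f$ in the projective space of forms of degree $2^L$ is a rational
variety of dimension
$$
\sum_{i=1}^L n_i\left(\binom{n_{i-1}+1}{2}-n_i\right).
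$$
\end{THM}

\tableofcontents

\section{Decomposition of square maps}\label{S:square}

We take the square case first. Its proof is short, and its recursion will serve
again for pyramids.

For a polynomial map $h$, write $dh$ for its Jacobian matrix and $\spn h$ for the
linear span of its components. The \emph{tails} of a circuit are the circuits
$(h_i,\dots,h_L)$. In complexity estimates, ``polynomial'' refers to $n$, $D$, the
bit length of the data, and a bound $N$ for the number of monomials allowed in a
component of a layer.

Our algorithms make polynomially many random choices. Each choice has only to
avoid a hypersurface of polynomial degree. By the Schwartz--Zippel lemma, if we
draw integers from a large enough range of polynomial size, then all choices are
good with probability at least $3/4$.

By interpolation, queries to $f$ give the restriction of $df$ to any affine
subspace of bounded dimension in polynomial time.

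\subsection{Removing the known layers}

The first lemma is an application of Newton iteration, in the manner of Bl\"aser
and Jindal \cite{BJ}.

\begin{lemma}\label{L:lift}
Let $f=g\circ H$, where $f$ and $g$ have degree at most $D$. Suppose that
$H:\C^n\to\C^w$ is dominant and is given by a known circuit over $\Q$, the product
of whose degrees is at most $D$. Then $g$ can be evaluated at any $z\in\Q^w$ in
polynomial time, using queries to $f$.
\end{lemma}

\begin{proof}
At a random point $x_0$ the matrix $dH(x_0)$ has a right inverse $B$. Thus
$H(x_0+Bu)=H(x_0)+u+E(u)$, where $E$ has no terms of degree less than two. Put
$v=z-H(x_0)$. The equation $u+E(u)=tv$ has a unique solution in $t\,\Q[[t]]^w$. We
find its first $D$ coefficients one at a time, evaluating $E$ through the circuit.
This gives a polynomial curve $x(t)$ of degree at most $D$ with
$$
f(x(t))\equiv g\big(H(x_0)+tv\big) \pmod{t^{D+1}}.
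$$
The left side is found from $D^2+1$ queries. The right side has degree at most $D$,
so it is obtained by truncation. Its value at $t=1$ is $g(z)$.

To bound the numbers involved, let $q$ be a common denominator of the entries of
$v$ and the coefficients of $E$, and let $M\ge1$ bound the sum of their absolute
values. Both can be taken of polynomial bit length. By induction, the $k$-th
coefficient of $u$ has denominator dividing $q^{2k-1}$. It is majorized by the
$k$-th coefficient of the solution of $U=Mt+MU^2/(1-U)$, hence by $(2M)^{O(k)}$.
\end{proof}

Let $f=g\circ h$, where $h$ is the first layer. A \emph{test for $h$} is a
randomized polynomial time procedure which uses queries to $f$ to produce linear
equations on an unknown polynomial $G$, of the kind allowed as a component of $h$.
Given any $G_0\notin\spn h$, for good random choices the equations must hold on
$\spn h$ and must exclude $G_0$.

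\begin{lemma}\label{L:rec}
Suppose that $h_1,\dots,h_{L-1}$ are dominant. Suppose that we have a test for the
first layer of each tail of depth at least two, valid after any rational linear
change of the inputs of that tail. Then the circuit can be reconstructed in
polynomial time.
\end{lemma}

\begin{proof}
Each run of a test lowers the dimension of the space of candidates until that space
is $\spn h$. So $N$ runs determine $\spn h$.

Assume that we know $h_k'=A_k^{-1}\circ h_k\circ A_{k-1}$ for $k<i$, where $A_0$ is
the identity. Then
$$
f=(h_L\circ\dots\circ h_i\circ A_{i-1})\circ(h_{i-1}'\circ\dots\circ h_1'),
$$
and Lemma \ref{L:lift} lets us query the first factor. These queries go directly to
$f$, so their cost does not compound with $i$. If $i=L$, we find
$h_L\circ A_{L-1}$ by interpolation. Otherwise we compute $\spn{h_i\circ A_{i-1}}$
and take its reduced row echelon basis as $h_i'$.

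With this choice, $A_i$ is a square submatrix of the coefficient matrix of
$h_i\circ A_{i-1}$, so its entries are integers. Their bit length $b_i$ satisfies
$b_i\le b+m_i(b_{i-1}+\log_2 n)+\log_2 N$, where $b$ is the bit length of the
original coefficients. Since $m_1\cdots m_L=D$, all $A_i$ and $h_i'$ have polynomial
size.
\end{proof}

\subsection{The critical hypersurface of the first layer}

The chain rule factors the Jacobian determinant of a composition. Factorizations of
this kind were used for derivatives in one variable by Alagar and Thanh \cite{AT},
and for Hessians under linear substitutions by Kayal \cite{Kayal}. Here one factor,
together with the kernel of $df$ along its zero set, determines the first layer.

\begin{prop}\label{P:adj}
Let $f=g\circ h$ be a composition of polynomial self-maps of $\C^n$, with
$\deg h\le m$ and $h(0)=0$. Suppose that $\Delta=\det dh$ has degree $n(m-1)$ and is
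coprime to $E=(\det dg)\circ h$. Let $G$ be a polynomial of degree at most $m$ with
$G(0)=0$. Then $G\in\spn h$ if and only if $\Delta$ divides every entry of the row
$dG\cdot\adj(df)$.
\end{prop}

\begin{proof}
We have $\adj(df)=\adj(dh)\adj(dg\circ h)$. Since $dh\cdot\adj(dh)=\Delta I$, the
condition is necessary. If it holds, multiplication on the right by $dg\circ h$ shows
that $\Delta$ divides $E\,dG\cdot\adj(dh)$. Hence $dG\cdot\adj(dh)=\Delta\lambda$ for
a row $\lambda$ of polynomials. The left side has degree at most $n(m-1)$, so
$\lambda$ is constant. Then $dG=\lambda\,dh$ and $G=\lambda h$.
\end{proof}

Let $\mathcal U$ be the set of square circuits such that, for all $1\le k\le i\le L$,
$$
\Delta_{k,i}=(\det dh_i)\circ h_{i-1}\circ\dots\circ h_k
$$
is irreducible over $\C$ and has degree $n(m_i-1)m_k\cdots m_{i-1}$. We use a theorem
of Ruppert \cite{Ru}: the ternary forms of degree $d\ge2$ which are zero or reducible
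over $\C$ are the common zeros of equations of degree less than $d^2$ in their
coefficients.

\begin{prop}\label{P:irr}
If $n\ge3$, the complement of $\mathcal U$ lies in a hypersurface of degree
$(nD)^{O(1)}$, whose equation involves only the terms of degree $m_i$ of each $h_i$.
\end{prop}

\begin{proof}
A polynomial with irreducible leading form is irreducible, so we may assume that each
$h_i$ is homogeneous of degree $m_i$. Fix $k\le i$. We first find one circuit for
which $\Delta=\Delta_{k,i}$ is irreducible.

Choose the layers before $h_i$ so that $H=h_{i-1}\circ\dots\circ h_k$ is
$(x_1^e,\dots,x_n^e)$. As $G$ runs over the forms of degree $m_i$, the equations
$dG(H(x))\,v=0$ define a linear system of ample divisors on
$\PP^{n-1}\times\PP^{n-1}$. It has no base points, as one sees by taking powers of
linear forms. For general $h_i$, Bertini's theorem and
\cite[III.7.9]{Hartshorne} show that
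$$
\Gamma=\{(x,v)\mid dh_i(H(x))\,v=0\}
$$
is smooth and connected, of dimension $n-2\ge1$.

The image of $\Gamma$ in the first factor is the zero set of $\Delta$. So
$\Delta\ne0$, and its zero set is irreducible. The fibers of the projection are linear
spaces, and by dimension the general one is a point. Near the image of such a point,
some minor of order $n-1$ of $dh_i\circ H$ is invertible. There, elimination of $v$
identifies $\Gamma$ with the scheme $\{\Delta=0\}$. This scheme is therefore
generically reduced, and $\Delta$ is irreducible.

By Bertini's theorem $\Delta$ stays irreducible on some plane. One of Ruppert's
equations is nonzero on this restriction. Regarded as a function of the circuit, it is
a polynomial of degree $(nD)^{O(1)}$, and $\Delta_{k,i}$ is irreducible wherever it is
nonzero. Take the product over all $k\le i$.
\end{proof}

\subsection{Proof of Theorem \ref{T:square}}

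By Proposition \ref{P:irr} it is enough to prove the following.

\begin{thm}
Every circuit in $\mathcal U$ can be reconstructed in polynomial time.
\end{thm}

\begin{proof}
The conditions defining $\mathcal U$ pass to tails, survive linear changes of the
inputs, and make all layers dominant. By Lemma \ref{L:rec} we only need a test for
$h=h_1$. We have
\begin{equation}\label{E:fact}
\det df=\Delta_{1,1}\Delta_{1,2}\cdots\Delta_{1,L}.
\end{equation}
The factor $\Delta=\Delta_{1,1}$ has degree $n(m_1-1)$, and the others have degree at
least $nm_1$. In particular Proposition \ref{P:adj} applies.

Choose a random affine map $\Pi:\C^2\to\C^n$. By the theorems of Bertini and Ruppert,
for $\Pi$ outside a hypersurface of polynomial degree each $\Delta_{1,i}\circ\Pi$ is
irreducible of the same degree as $\Delta_{1,i}$. Compute $df\circ\Pi$ and factor its
determinant over $\Q$, which takes polynomial time \cite{Kaltofen}. The factor of least
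degree is $\Delta\circ\Pi$, up to a constant. Output the linear equations on $G$ which
say that it divides $(dG\cdot\adj(df))\circ\Pi$.

These equations hold on $\spn h$. If $G_0\notin\spn h$, some entry of
$dG_0\cdot\adj(df)$ is coprime to $\Delta$. The restrictions of this entry and of
$\Delta$ to the random line $t\mapsto\Pi(t,0)$ then have nonzero resultant, and $G_0$ is
excluded.
\end{proof}

\section{Reconstruction of pyramids}\label{S:pyr}

Write $f=g\circ h$, where $h=(F_1,\dots,F_w)$ is the first layer of a pyramid. With a
single output there is no Jacobian determinant to factor. We compute instead the
tangent spaces to the fibers of $h$.

A vector field tangent to these fibers gives a relation among the partial derivatives of
$f$. The fields supplied by Cramer's rule have degree $w$, which is too large to search
for. We show that on a subspace of bounded dimension there are enough such relations of
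bounded degree, and that the later layers add no others. Restriction of partial
derivatives to a small subspace is also the basis of the method of \cite{GKS}.

Put $R=\C[y_1,\dots,y_a]$, with $a\ge2$, and let $R_t$ be its part of degree $t$. A
matrix over $R$ is \emph{$t$-injective} if it kills no nonzero column with entries in
$R_t$.

\subsection{Lemmata}

The first lemma is a case of the de Rham--Saito division lemma \cite{Saito}, combined
with a count of degrees as in \cite[\S4.3]{CPV}.

\begin{lemma}\label{L:div}
Suppose that the zero set of $\Theta=dF_1\wedge\dots\wedge dF_w$ has codimension at least
two. A quadratic form $G$ with $dG\wedge\Theta=0$ belongs to $\spn h$.
\end{lemma}

\begin{proof}
Where $\Theta\ne0$ we have $dG=\sum\lambda_k\,dF_k$ for unique regular functions
$\lambda_k$. They extend to $\C^n$ and are homogeneous of degree zero. Hence they are
constant, and $G=\sum\lambda_kF_k$.
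\end{proof}

The other three lemmas provide the examples needed to prove genericity. The first of them
is classical.

\begin{lemma}\label{L:band}
Let $M$ be the $r\times(r+a-1)$ matrix with entries $M_{kl}=y_{l-k+1}$, where $y_i=0$
unless $1\le i\le a$. Then $M:R_{j-1}^{r+a-1}\to R_j^r$ is surjective for $j\ge r$.
\end{lemma}

\begin{proof}
Give $y_i$ the weight $i^2$. In the minor on the columns $l_1<\dots<l_r$, the diagonal term
$\prod_k y_{l_k-k+1}$ is the only term of least weight, by the rearrangement inequality.
Every monomial of degree $r$ is such a diagonal term. So the maximal minors span $R_r$. By
Cramer's rule they annihilate the cokernel of $M$.
\end{proof}

\begin{lemma}\label{L:block}
Let $u_1,\dots,u_{r+c}\in R_e$, where $c\ge0$, and suppose that any $c+1$ of them have a
common zero set of codimension $c+1$. Then the $r\times(r+c)$ matrix with entries
$l^k u_l$ is $t$-injective for $t<re$.
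\end{lemma}

\begin{proof}
Up to nonzero Vandermonde factors, the maximal minors are the products of $r$ distinct
$u_l$. They all vanish exactly where at least $c+1$ of the $u_l$ do, which is a set of
codimension $c+1$. For an $r\times(r+c)$ matrix whose maximal minors have this codimension,
the Buchsbaum--Rim complex is exact \cite[Theorem A2.10]{Eisenbud}. Thus the kernel is
generated by columns whose nonzero entries are maximal minors, up to sign. These have
degree $re$.
\end{proof}

\begin{lemma}\label{L:top}
Let $3\le c\le a$, $Q_1=\sum_{l=1}^c x_l^2$ and $Q_2=\sum_{l=1}^c l\,x_l^2$. The row
$d(Q_1Q_2)$, evaluated at $(y_1^e,\dots,y_c^e)$, is $t$-injective for $t<2e$.
\end{lemma}

\begin{proof}
The ring $R$ is free over $\C[y_1^e,\dots,y_c^e]$, with a basis of monomials. A relation of
degree less than $2e$ would therefore give a nonzero constant or linear vector field
annihilating $Q_1Q_2$. After multiplying by a variable if necessary, we get a linear field
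$v$, say with matrix $T$.

Since $Q_1$ and $Q_2$ are coprime, $v(Q_1)=\mu Q_1$ and $v(Q_2)=-\mu Q_2$ for a constant
$\mu$. The coefficients of $x_l^2$ give $2T_{ll}=\mu=-\mu$. For $k\ne l$, those of $x_kx_l$
give $T_{kl}+T_{lk}=0$ and $kT_{kl}+lT_{lk}=0$. Hence $T=0$, a contradiction.
\end{proof}

\subsection{The tangent spaces to the fibers}

Fix $j\ge1$. For a linear map $V:\C^a\to\C^n$ consider two conditions:
\begin{enumerate}
\item[(A)] the map $dh\circ V:R_{j-1}^n\to R_j^w$ is surjective;
\item[(B)] the row $dg\circ h\circ V$ is $(j+1)$-injective.
\end{enumerate}

\begin{prop}\label{P:tangent}
Assume {\rm(A)} and {\rm(B)}, and put $y^0=(1,0,\dots,0)$. Then the zero set of $\Theta$ has
codimension at least two, and
\begin{equation}\label{E:ker}
\ker dh(Vy^0)=\{\,s(y^0)\mid s\in R_j^n,\ (df\circ V)\,s=0\,\}.
\end{equation}
\end{prop}

\begin{proof}
By (A), $dh(Vy)$ has rank $w$ for every $y\ne0$. So $V$ is injective, and its image meets the
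cone $\{\Theta=0\}$ only at the origin. This cone has codimension at least $a\ge2$.

By the chain rule and (B), a column $s\in R_j^n$ is killed by $df\circ V$ if and only if it is
killed by $dh\circ V$. This gives the inclusion $\supset$.

For the other inclusion write $dh\circ V=\sum y_iB_i$ and let $B_1v=0$. By (A) there are
$s_i\in R_{j-1}^n$ with $(dh\circ V)s_i=y_1^jB_iv$. The column
$$
s=y_1^j\,v-\sum_{i\ge2}y_is_i
$$
is killed by $dh\circ V$, and $s(y^0)=v$.
\end{proof}

\subsection{Deep pyramids}

Condition (A) needs $j$ to be large and condition (B) needs it to be small. We now show that
one pair $(a,j)$ works for all sufficiently deep pyramids.

Since $0<\sigma-1<2(\rho-1)$, we can choose integers $p\ge2$ and $a$ with
$$
(\sigma-1)p<a-1<(\rho-1)(2p-2),\qquad a\ge(\sigma+1)^2 .
$$
Put $j=2p-2$. Choose $w_0\ge2$ so that every $w\ge w_0$ satisfies
\begin{equation}\label{E:w0}
a+(a-1)\lceil w/j\rceil\le(\rho-1)w,\qquad
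(\sigma-1)w+1\le(a-1)\lfloor w/p\rfloor .
\end{equation}
Finally put $L_0=w_0+j$. All these numbers depend only on $\rho$ and $\sigma$.

\begin{prop}\label{P:deep}
For widths satisfying \eqref{E:pyr} with $L\ge L_0$, conditions {\rm(A)} and {\rm(B)} hold on a
nonempty open subset of the space of all $(V,h_1,\dots,h_L)$.
\end{prop}

\begin{proof}
The parameter space is irreducible. So finitely many open conditions hold together as soon as
each of them holds somewhere. We shall use that the widths decrease strictly, whence
$n_i\ge L-i+1$.

\smallskip
\emph{Condition} (A). Here $w=n_1\ge w_0$. Write $w$ as a sum of $\lceil w/j\rceil$ positive
integers $r\le j$, and let $M$ be the direct sum of the corresponding matrices of Lemma
\ref{L:band}. It has $w+(a-1)\lceil w/j\rceil$ columns, which is at most $n-a$ by \eqref{E:w0}.
Take
$$
V(y)=(y,0),\qquad F_k=\sum_l M_{kl}(x_1,\dots,x_a)\,x_{a+l}.
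$$
The columns of $M$ are among those of $dh\circ V$, so (A) holds.

\smallskip
\emph{Reduction of} (B) \emph{to single layers.} Put $z_i=h_i\circ\dots\circ h_1\circ V$ and
$$
M_i=dh_i\circ z_{i-1}\quad(2\le i\le L-2),\qquad
M_{L-1}=d(h_L\circ h_{L-1})\circ z_{L-2}.
$$
Then $dg\circ h\circ V=M_{L-1}\cdots M_2$. For $i\le L-2$ the entries of $M_i$ have degree
$2^{i-1}$. A column of degree $j+1$ thus has degree $j+2^{i-1}-1$ when it reaches $M_i$. It is
enough to find, for each $2\le i\le L-1$ separately, parameters for which
\begin{equation}\label{E:inj}
M_i\text{ is }(j+e-1)\text{-injective},\qquad\text{where } e=2^{i-1}.
\end{equation}

Let $a'=\min(a,n_{i-1})$. The components of $z_{i-1}$ can be made arbitrary linear combinations of
$y_1^e,\dots,y_{a'}^e$. To do so take $V(y)=(y_1,\dots,y_{a'},0,\dots,0)$, let
$h_1,\dots,h_{i-2}$ square the first $a'$ coordinates, and let $h_{i-1}$ form the required
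combinations of their squares.

\smallskip
\emph{The case $i\le L-2$.} Put $r_0=p$ if $n_i\ge w_0$, and $r_0=2$ otherwise. In both cases
\begin{equation}\label{E:split}
n_{i-1}-n_i\le(a-1)\lfloor n_i/r_0\rfloor,\qquad j\le(r_0-1)e .
\end{equation}
If $n_i\ge w_0$, this follows from \eqref{E:pyr}, \eqref{E:w0} and $e\ge2$. If $n_i<w_0$, the first
inequality follows from $n_{i-1}-n_i\le\sigma n_i\le3\sigma\lfloor n_i/2\rfloor$ and
$3\sigma\le a-1$. The second holds because $i-1\ge L-n_i>j$.

By \eqref{E:split} we can divide the inputs and outputs of $h_i$ into $\lfloor n_i/r_0\rfloor$
blocks, each with some number $r\ge r_0$ of outputs and $r+c$ inputs, where $0\le c\le a-1$. Since
$c<n_{i-1}$, we have $c+1\le a'$. On a block with inputs $x_1,\dots,x_{r+c}$ take the outputs
$$
\tfrac12\sum_{l=1}^{r+c}l^k x_l^2,\qquad 1\le k\le r .
$$
Take the components of $z_{i-1}$ to be general combinations of $y_1^e,\dots,y_{a'}^e$. Any $c+1$ of
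them vanish together in codimension $c+1$. So $M_i$ is a direct sum of matrices as in Lemma
\ref{L:block}. Since $j+e-1<r_0e$, we obtain \eqref{E:inj}.

\smallskip
\emph{The case $i=L-1$.} The number $c=n_{L-2}$ satisfies $3\le c\le\sigma(\sigma+1)+1\le a$. So we
can take $z_{L-2}=(y_1^e,\dots,y_c^e)$. Since $n_{L-1}\ge2$, we can also take
$h_L\circ h_{L-1}=Q_1Q_2$. Now $e=2^{L-2}\ge j$, and Lemma \ref{L:top} gives \eqref{E:inj}.
\end{proof}

\subsection{Shallow pyramids}

For the last few layers we use the points of high multiplicity of $f$. Singular loci play a similar
role for formulas in \cite{GKQ}.

Let $S=\C[x_1,\dots,x_n]$ and $\ell=2^{L-1}$, the degree of $g$. Let $I\subset S$ be the ideal
generated by the partial derivatives of $f$ of order $\ell-1$, and let $J=(F_1,\dots,F_w)$. Since
$f\in J^\ell$, we have $I\subset J$. For $t\ge0$ consider the condition
\begin{enumerate}
\item[(C$_t$)] $F_1,\dots,F_w$ is a regular sequence and $I_{t+2}=J_{t+2}$.
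\end{enumerate}
It implies (C$_{t+1}$). If it holds and $n>w$, then $J$ is saturated, being a complete intersection
of codimension less than $n$. Thus $J$ is the saturation of $I$, and
\begin{equation}\label{E:sat}
\spn h=\{\,G\in S_2\mid G\cdot S_t\subset I\,\}.
\end{equation}

\begin{prop}\label{P:shallow}
Let $n_0>\dots>n_L=1$ and $L\ge2$. For some $t$, condition {\rm(C$_t$)} holds on a nonempty open set
of quadratic circuits of these widths.
\end{prop}

\begin{proof}
The dimension of $J_{t+2}$ is constant on the open set of regular sequences, and that of $I_{t+2}$ is
lower semicontinuous. So (C$_t$) is open. It remains to find one circuit for which $J$ is a complete
intersection and $I$, $J$ agree away from the origin.

Choose $h_2,\dots,h_L$ so that no nonzero constant vector field annihilates $g$. For instance, let
$g$ be a power of a nondegenerate quadratic form. Take $h$ general. By Bertini's theorem the $F_k$
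form a regular sequence, and $dh$ has rank $w$ at every $x\ne0$ with $h(x)=0$.

By Euler's formula, $I$ contains all derivatives of $f$ of order at most $\ell-1$. The ideal which
these generate does not depend on the choice of local coordinates. Near a point $x\ne0$ with $h(x)=0$,
take the $F_k$ as part of a coordinate system. The derivatives of $g$ of order $\ell-1$ span all linear
forms, by the choice of $g$. So $I=J$ near $x$.

We must still show that $f$ has multiplicity less than $\ell$ wherever $h\ne0$. Fix a point of
$\PP^{n-1}$, say $x=(1,0,\dots,0)$, and write
$$
h(1,v)=z+Bv+q(v),\qquad v\in\C^{n-1}.
$$
The vector $z$, the matrix $B$ and the quadratic map $q$ are independent coordinates on the space of
all $h$. Suppose that $z\ne0$ and that $f$ has multiplicity at least $\ell$ at $x$. Then $g(z)=0$. The
lowest homogeneous part $g_z$ of $g(z+\cdot)$ has degree $\mu<\ell$, since otherwise the constant field
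$z$ would annihilate $g$. The part of degree $\mu$ of $f(1,v)$ is $g_z(Bv)$, and it must vanish. So each
of the $n-1$ columns of $B$ lies on the hypersurface $g_z=0$.

Together with $g(z)=0$, this confines $h$ to a set of codimension at least $n$. As $x$ varies in
$\PP^{n-1}$, these sets do not contain a general $h$.
\end{proof}

\subsection{Proof of Theorem \ref{T:pyramid}}

Only finitely many shapes satisfy \eqref{E:pyr} with $2\le L<L_0$. Fix one $t$ for which Proposition
\ref{P:shallow} holds for all of them. Let $\mathcal V$ be the set of pyramids such that
\begin{itemize}
\item every tail of depth at least $L_0$ satisfies (A) and (B) for some $V$;
\item every other tail of depth at least two satisfies (C$_t$).
\end{itemize}
The following is a precise form of Theorem \ref{T:pyramid}.

\begin{thm}
For each shape, the complement of $\mathcal V$ lies in a hypersurface of degree $n^{O(1)}$. Every pyramid
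in $\mathcal V$ can be reconstructed in polynomial time.
\end{thm}

\begin{proof}
Tails of pyramids are pyramids. Recall that $a$ and $j$ are constants and that $D=n^{O(1)}$. The linear
maps in (A) and (B) are given by matrices of size $n^{O(1)}$, whose entries have degree $O(D)$ in $V$ and
the coefficients of the circuit.

For a tail of depth at least $L_0$, Proposition \ref{P:deep} gives a nonzero maximal minor of each matrix.
Expand the product of the two minors as a polynomial in $V$, and take one nonzero coefficient. Wherever this
coefficient is nonzero, (A) and (B) hold for some $V$. For each shorter tail, Proposition \ref{P:shallow}
gives a nonzero polynomial of bounded degree which vanishes wherever (C$_t$) fails. The product over all
tails proves the first assertion.

The conditions defining $\mathcal V$ survive linear changes of the inputs of a tail. Both (A) and (C$_t$)
make its first layer dominant. By Lemma \ref{L:rec} we only need a test for the first layer $h$ of a pyramid
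in $\mathcal V$ of depth $L\ge2$.

If $L<L_0$, then $n$ and $D$ are bounded. We interpolate $f$ and use the equations \eqref{E:sat}.

If $L\ge L_0$, choose $V$ at random. Conditions (A) and (B) hold for $V$ outside a hypersurface of polynomial
degree. Interpolate the row $df\circ V$, whose entries are forms of degree $D-1$ in $a$ variables. Solve the
linear system $(df\circ V)s=0$ for $s\in R_j^n$, which has $O(n)$ unknowns. By \eqref{E:ker} this gives
$\ker dh(x)$ at the random point $x=Vy^0$. Output the equations
$$
dG(x)\,v=0\qquad\text{for all }v\in\ker dh(x).
$$
They hold on $\spn h$. If $G_0\notin\spn h$, then $dG_0\wedge\Theta\ne0$ by Proposition \ref{P:tangent} and
Lemma \ref{L:div}. This form has coefficients of degree $w+1$, so it does not vanish at the random point $x$.
Hence $G_0$ is excluded.
\end{proof}

\section{Geometry of the composition map}

We now describe the general fiber and the image of the map which sends a circuit to the polynomial it computes.

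\subsection{The general fiber}

\begin{prop}\label{P:fiber}
In either case of Theorem \ref{T:unique}, let $(h_1,\dots,h_L)$ be general. Any circuit $(h_1',\dots,h_L')$ of
the same kind and shape which computes the same $f$ is equivalent to it.
\end{prop}

\begin{proof}
We argue by induction on $L$, the case $L=1$ being clear. It is enough to show that $\spn{h_1'}=\spn{h_1}$. After
an equivalence we then have $h_1'=h_1$, and since $h_1$ is dominant the two remaining tails compute the same map.
Write $f=g'\circ h_1'$.

In the square case take the circuit in $\mathcal U$. By \eqref{E:fact}, $\det df$ has degree $n(D-1)$. The factor
$(\det dg')\circ h_1'$ has degree at most $n(D-m_1)$. So $\det dh_1'$ has degree exactly $n(m_1-1)$, and it must be
a constant multiple of $\Delta_{1,1}$. It divides $dG\cdot\adj(df)$ for every component $G$ of $h_1'$. By
Proposition \ref{P:adj} these $n$ independent components lie in $\spn{h_1}$.

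In the quadratic case assume (C$_t$), as Proposition \ref{P:shallow} allows. The ideal $J'$ generated by the $w$
components of $h_1'$ contains $I$, so it has codimension $w<n$. It is thus a complete intersection and is saturated.
Hence it contains the saturation $J$ of $I$. This gives $\spn{h_1}\subset\spn{h_1'}$, and equality follows by
dimension.
\end{proof}

\subsection{A tower of Grassmann bundles and proof of Theorem \ref{T:unique}}

Only the assertion about the image remains. We parametrize it by a tower of Grassmann bundles, as is done for spaces
of foliations in \cite[\S4.4]{CPV}.

Let $U_0$ be the space of linear forms on $\C^n$. Let $X$ be the variety of sequences $(U_1,\dots,U_L)$ in which
$U_i\subset\Sym^2U_{i-1}$ is a subspace of dimension $n_i$. It is obtained from a point by $L$ successive Grassmann
bundles. So it is rational, and it has the dimension stated in the theorem.

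Choosing bases of the $U_i$ identifies the points of $X$ with quadratic circuits whose layers have linearly independent
components, up to equivalence and scaling of the output. By Proposition \ref{P:fiber} the rational map
$X\dashrightarrow\PP(S_D)$ is generically injective. In characteristic zero it is therefore birational onto the closure
of its image. \qed

\subsection{Universality of pyramids}

\begin{prop}\label{P:universal}
Let $P$ be a form of degree $d$ computed by an arithmetic circuit with $s$ gates, inputs included. Let $x_0$ be a new
variable. Some pyramid with $(sd)^{O(1)}$ inputs computes $x_0^{2^L-d}P$.
\end{prop}

\begin{proof}
By the depth reduction of Valiant, Skyum, Berkowitz and Rackoff \cite{VSBR}, $P$ has a circuit of size $(sd)^{O(1)}$ with
$k=O(\log 2d)$ levels of binary products, separated by linear combinations. Carrying values forward, we write $P$ as a
composition of $k$ maps of degree at most two between spaces of dimension at most $W=(sd)^{O(1)}$.

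Homogenize each map with one new input, and add the square of that input as a new output. The resulting $k$ quadratic
layers compute the pair $(x_0^{2^k},x_0^{2^k-d}P)$. Put $L=k+\lceil\log_\rho(W+1)\rceil$. Continue with layers
$(u,v)\mapsto(u^2,uv)$, and take $(u,v)\mapsto uv$ as layer $L$.

For the widths $n_{i-1}=\lceil\rho n_i\rceil$ we have $n_k\ge W+1$ and $n_{L-1}\ge2$. So these layers fit into a pyramid,
whose unused gates we set to zero. It has $n\le(\sigma+1)^L=(sd)^{O(1)}$ inputs.
\end{proof}

\end{document}
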